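# Random assignments, travelling salesman tours and Hamilton cycles in sparse digraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let the costs of travel between ordered pairs of $n$ cities be independent and uniform on $[0,1]$, or exponential. The cost $\mathrm{ATSP}$ of the cheapest tour is at least the cost $\mathrm{AP}$ of the cheapest assignment. We prove that $n(\mathrm{ATSP}-\mathrm{AP})$ converges in distribution. The limit is the sum of the points of a Poisson process having on average $-\log(1-y/(e^y-1))$ points above $y$. The proof splits every city in two and joins the halves again at random. The same method shows that a random digraph with $cn$ arcs and all in- and out-degrees at least two is Hamiltonian, with probability tending to one, for every $c>2$.

## 1. Introduction

A salesman has to visit $n$ cities, and the cost of going from $i$ to $j$ need not equal the cost of going back. The asymmetric travelling salesman problem asks for the cheapest cyclic permutation of the cities. Allowing all permutations gives the assignment problem, which is easy to solve and provides a lower bound. For independent uniform costs this bound is very good: $\mathrm{AP}$ tends to $\zeta(2)$ [1], while $\mathrm{ATSP}-\mathrm{AP}$ tends to zero [12].

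How large is the difference? We show that its order is $1/n$ and find its limit law. In the limit, each short cycle of the optimal assignment must be broken at its cheapest point, and merging the long cycles costs nothing. We also treat a counterpart without costs, the existence of a Hamilton cycle in a sparse random digraph of minimum degree two.

The question goes back to Karp [12]. His upper bound was improved to $O(n^{-1/2})$ by Karp and Steele [13], and to $O(\log^4n/(n\log\log n))$ by Dyer and Frieze [7]. The best bounds known to us are due to Frieze and Sorkin [11]. They proved that the difference is $O(\log^2 n/n)$ with high probability and has mean $\Omega(1/n)$, which left its order open. For digraphs with $cn$ arcs and minimum degree two, Frieze [9] found a cycle cover for all $c\ge2$, and Cooper and Frieze [5] recently found a Hamilton cycle when $c$ is sufficiently large. Minimum degree one is treated in [4].

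Our plan has a parallel in the study of giant components by Britton, Janson and Martin-Löf [3]. They handle small components by a local exploration. To show that the large components merge, they split vertices and coalesce the parts at random, which supplies fresh randomness without changing the model. We do this with cycles in place of components. Several other ingredients are classical. The uniformity of the optimal permutation was used by Karp [12]. Short cycles are removed before long ones are merged in [7, 10, 11]. Conditioning on an optimal basis is the method of [8].

Section 2 defines the models, and Section 3 motivates and states the results. Section 4 contains two general lemmas. The theorems are proved in Sections 5 and 6.

## 2. Models

Limits are taken as $n\to\infty$, and *whp* means with probability tending to one.

### 2.1. Costs

Let $\xi_{ij}$, $i,j\in[n]$, be random costs.

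**Condition 2.1.** The $\xi_{ij}$ are independent and non-negative. Their common law does not depend on $n$, and near $0$ it has a density of the form $1+O(x)$.

This covers the uniform and the standard exponential laws. Let $\mathrm{AP}$, $\mathrm{AP}^\circ$ and $\mathrm{ATSP}$ be the minima of $\sum_i\xi_{i\sigma(i)}$ over all permutations, over permutations without fixed points, and over $n$-cycles, respectively.

### 2.2. Digraphs

Let $D^{\ge2}_{n,m}$ be uniformly distributed over the digraphs on $[n]$ with $m$ arcs, no loops or repeated arcs, and all in- and out-degrees at least two. We assume $m/n\to c\in(2,\infty)$.

We use the customary multigraph version, cf. [4, 9]. Choose two independent words, each uniform among the words in $[n]^m$ containing every letter at least twice. Their $i$th letters are the tail and the head of the $i$th arc. Conditioning on no loops or repeated arcs gives $D^{\ge2}_{n,m}$.

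The letter counts of each word are independent truncated Poisson variables conditioned on their sum, an event of probability $\Omega(n^{-1/2})$. By Chebyshev's inequality, both degree sequences therefore satisfy $\sum_i3^{d_i}=O(n)$ whp, and their empirical laws converge in probability to the law with generating function
$$\varphi(z)=\frac{e^{\lambda z}-1-\lambda z}{e^\lambda-1-\lambda},\qquad \varphi'(1)=c. \tag{2.1}$$
In particular, whp all degrees are at most $\log n$. For such degrees the number of loops and repeated pairs is asymptotically Poisson with bounded mean. Hence whp statements pass from the multigraph to $D^{\ge2}_{n,m}$.

### 2.3. Splitting the vertices

In either model, split each city into a *row*, carrying its outgoing arcs, and a *column*, carrying its incoming arcs. The law of the resulting bipartite structure is invariant under permutations of the rows. We may thus generate it first, and then glue column $j$ to row $\pi(j)$, where $\pi$ is an independent uniform bijection.

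Before gluing, choose a perfect matching, and let $r(j)$ be the row matched to column $j$. The *exchange digraph* has the columns as vertices, and an arc $j\to k$ whenever row $r(j)$ is adjacent to column $k\neq j$. In the cost model it is complete.

Every perfect matching has the form $r(j)\mapsto\gamma(j)$, where $\gamma$ is a product of disjoint cycles of the exchange digraph. After gluing, this matching becomes the permutation
$$\gamma\rho,\qquad \rho:=r^{-1}\pi .$$
Here $\rho$ is uniform and independent of the exchange digraph. We want to choose $\gamma$ so that $\gamma\rho$ is an $n$-cycle.

We generate $\rho$ in two steps. First we choose its cycle type and realize it by a permutation $\rho_0$ of $n$ *slots*. Then we put the vertices into the slots by a uniform bijection. Recall that whp there are between $2$ and $2\log n$ cycles. The number of cycles of length $\ell$ has mean $1/\ell$, and these numbers converge jointly to independent $\mathrm{Po}(1/\ell)$ variables.

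## 3. Main results

The discussion before each theorem is motivation only.

### 3.1. The assignment gap

Multiply all costs by $n$. Aldous [1] showed that the cost of a typical arc of the optimal assignment then has limiting tail
$$h(y):=\frac{y}{e^y-1},\qquad y>0 .$$
An arc is used exactly when its cost lies below a threshold determined by the other costs. Given that it is used, its cost is nearly uniform below the threshold. The price of forbidding the arc is the threshold minus its cost, so this price should also have tail $h$.

A tour must omit an arc from every cycle of the optimal assignment. The arcs of a short cycle are unrelated in the bipartite structure, since they only meet through the gluing. A cycle of length $\ell$ should therefore contribute the least of $\ell$ independent prices.

Accordingly, let $N_\ell\sim\mathrm{Po}(1/\ell)$ and $Y_{\ell,i}$ all be independent, with $\mathbb P(Y_{\ell,i}>y)=h(y)^\ell$, and put
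$$Z:=\sum_{\ell\ge1}\sum_{i=1}^{N_\ell}Y_{\ell,i},\qquad Z^\circ:=\sum_{\ell\ge2}\sum_{i=1}^{N_\ell}Y_{\ell,i}.$$
The terms of $Z$ form a Poisson process with on average $-\log(1-h(y))$ points above $y$. This function is integrable and is unbounded near $0$, so $0<Z<\infty$ almost surely.

**Theorem 3.1.** *Under Condition 2.1,*
$$n(\mathrm{ATSP}-\mathrm{AP})\xrightarrow{d}Z,\qquad n(\mathrm{ATSP}-\mathrm{AP}^\circ)\xrightarrow{d}Z^\circ .$$

### 3.2. Sparse digraphs

For $m=2n$ the exchange digraph is a union of a few disjoint cycles, so there is little choice of $\gamma$. Indeed, a random 2-regular digraph is whp not Hamiltonian, see [6]. For $c>2$ the exchange digraph branches, and it should have short cycles through almost every vertex. These turn out to be enough.

**Theorem 3.2.** *If $m/n\to c\in(2,\infty)$, then whp $D^{\ge2}_{n,m}$ has a directed Hamilton cycle.*

### 3.3. Examples

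The largest term of $Z$ is at most $y$ with probability $1-h(y)$. It thus has the same law as the cost of a single arc of the optimal assignment. Expanding $h^\ell$ in powers of $e^{-y}$ gives
$$\mathbb EZ=\sum_{k\ge1}\frac1{k^2}\Bigl(1+\frac{k-1}k+\frac{(k-1)(k-2)}{k^2}+\cdots\Bigr)\approx2.84,$$
and $\mathbb EZ^\circ=\mathbb EZ-\zeta(2)\approx1.19$. These are the means of the limit laws. We do not prove convergence of moments.

## 4. Preliminaries on permutations and expanders

The first lemma is the gluing step. We identify a directed cycle with the cyclic permutation it defines.

**Lemma 4.1.** *Let $q=n^{1/50}$, and let $\rho_0$ have at most $2\log n$ cycles. Suppose that at most $q$ vertices have been placed in slots, and that the others are placed uniformly at random. Let the following disjoint cycles, of lengths between $2$ and $q$, be given in advance:*

- *for each cycle $C$ of $\rho_0$, a cycle $\gamma_C$ containing exactly one placed vertex, whose slot is in $C$;*
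- *$\lceil n^{1/10}\rceil$ spare cycles of even length containing no placed vertex.*

*Then whp, uniformly in these data, $\gamma\rho$ is an $n$-cycle for a product $\gamma$ of some of the $\gamma_C$ and at most $2\log n$ spare cycles. Also, whp $\bigl(\prod_{|C|=1}\gamma_C\bigr)\rho$ has no fixed point.*

*Proof.* Put $b=n/q^3$, and call a cycle *long* if its length is at least $b$.

*Step 1: short cycles.* Let $\gamma$ be the product of the $\gamma_C$ with $|C|<b$, and expose the slots of its $O(q\log n)$ unplaced vertices. With probability $1-O(q^2b\log^2n/n)=1-o(1)$, they all lie in long cycles, and any two in the same cycle are at least $b$ steps apart in both directions. Assume this.

From a vertex $x$ in the support of $\gamma$, the permutation $\gamma\rho$ follows $\rho$ until it would reach the next support vertex $x'$, and goes to $\gamma(x')$ instead. If $x$ is in a long cycle, this stretch has at least $b$ vertices. If $x$ is in a short cycle, then $x'=x$ and $\gamma(x)$ is in a long cycle. Thus every cycle of $\gamma\rho$ meeting the support is long, and the remaining ones are long cycles of $\rho$. The same argument for $\prod_{|C|=1}\gamma_C$ gives the last assertion.

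*Step 2: long cycles.* We try the spare cycles one at a time, exposing their slots. Only $o(b)$ slots are ever exposed. The current permutation $\sigma$, viewed on the slots, is determined by what has been exposed. Suppose that it has at least two cycles, all long.

Let $S$ be the set of slots of the next spare cycle, and $k=|S|$. Call $S$ *admissible* if it meets at least two cycles of $\sigma$, and any two of its points in one cycle are at least $b$ steps apart in both directions. Placing the points one by one shows that this has conditional probability at least
$$\frac b{2n}\bigl(1-O(q^2b/n)\bigr)\ge\frac1{3q^3}.$$

Given $S$, the spare cycle acts as a uniform $k$-cycle $\tau$ on $S$. If $\sigma_S$ is the first-return permutation of $\sigma$ on $S$, then that of $\tau\sigma$ is $\tau\sigma_S$. Fix $s_1\in S$ and reveal $s_{i+1}=\tau(s_i)$ successively. Step $i$ adds the arc $\sigma_S^{-1}(s_i)\to s_{i+1}$ to the known part of $\tau\sigma_S$. At most one of the $k-i$ candidates for $s_{i+1}$ closes a cycle. So, with probability at least
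$$\prod_{i=1}^{k-2}\Bigl(1-\frac1{k-i}\Bigr)=\frac1{k-1},$$
the first $k-2$ arcs close no cycle, and then $\tau\sigma_S$ has at most two cycles.

If this happens and $S$ is admissible, replace $\sigma$ by $\tau\sigma$. Otherwise discard the spare cycle. After a replacement all cycles are still long, as in Step 1, and their number has decreased. This is clear if $S$ met at least three cycles. If it met two, they have become one, since $\tau$ is an odd permutation.

Each trial succeeds with conditional probability at least $1/(3q^4)=n^{-2/25}/3$. We have $n^{1/10}$ trials and need at most $2\log n$ successes, so whp we reach an $n$-cycle. ∎

The second lemma is a standard ball-growing argument.

**Lemma 4.2.** *Fix $0<\alpha\le1/10$ and let $N$ be large. Let $A$ be a digraph on $N$ vertices in which every set of size between $\alpha N$ and $(1-\alpha)N$ has more than $2N/\log N$ external out-neighbours, and likewise in-neighbours. For every set $W$ with $|W|\le N/\log N$, there is a set $G(W)$ of at least $(1-3\alpha)N$ vertices whose directed distances from each other in $A-W$ are at most $\log^3N$. In particular, each of them lies on a cycle of $A-W$ of length at most $2\log^3N$.*

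*Proof.* Let $d=\lceil2\log^2N\rceil$ and start from $A-W$. Suppose that some out-ball of radius $d$ in the current digraph has at most $N/2$ vertices. Since $(1+1/\log N)^d>N$, a smaller ball $B$ with the same centre has at most $|B|/\log N$ external out-neighbours. Delete $B$ and these neighbours, and repeat.

The union of the deleted balls always has at most $2N/\log N$ external out-neighbours in $A$, and it grows by at most $N/2$ at a time. It therefore never reaches size $\alpha N$. When we stop, each remaining vertex reaches more than $N/2$ vertices in $d$ steps.

Do the same for in-balls, starting again from $A-W$. Let $G(W)$ consist of the vertices surviving both procedures. The out-ball of one such vertex meets the in-ball of any other. ∎

## 5. The assignment gap

Until the end of Subsection 5.5, the costs are exponential with mean $n$, which absorbs the factor $n$ in the theorem. Put $\Lambda=\lceil\log^2n\rceil$. The symbols $\tilde O$ and $\tilde\Omega$ hide fixed powers of $\log n$.

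### 5.1. The dual tree

We first describe an optimal dual solution exactly. Part (i) below is a theorem of Nair, Prabhakar and Sharma [14], and (iii) is the principle of [8]. We recall a similar change of variables from recent work on the fluctuations of $\mathrm{AP}$, and claim no novelty for this lemma.

For $w\in\mathbb R^n$, write $w_{(1)}\le\dots\le w_{(n)}$ for the ordered coordinates, and put
$$\Phi(u)=\frac1n\sum_j(u-w_j)_+ .$$

**Lemma 5.1.** *Let $r$ be the optimal assignment. There are random numbers $w_j,U_j$ and a random tree on $[n]$, with root $o$ and parent map $p$, such that*
$$a(j,k):=\xi_{r(j)k}-U_j+w_k\ge0,$$
*with equality for $k=j$ and $k=p(j)$, and such that the following hold.*

1. *The gaps $w_{(i+1)}-w_{(i)}$ are independent exponentials with rates $i(n-i)/n$.*
2. *Given $w,o,U_o$, the pairs $(U_j,p(j))$, $j\ne o$, have the law of independent pairs with*
$$\mathbb P(U_j\in du,\ p(j)=k)=\tfrac1n\, e^{\Phi(w_j)-\Phi(u)}\,\mathbf 1\{u>\max(w_j,w_k)\}\,du, \tag{5.1}$$
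*conditioned on $p$ having no cycle or loop. The conditioning event has probability $e^{-\Phi(w_o)}/n$.*
3. *Given $\mathcal F=\sigma(w,U,o,p,r)$, the $a(j,k)$ with $k\notin\{j,p(j)\}$ are independent, and each is $(w_k-U_j)_+$ plus an exponential of mean $n$.*

*Proof.* Leave out row $n$, and consider the transportation problem with supply $n$ at each other row and demand $n-1$ at each column. No proper non-empty set of rows and columns is balanced, so every basic feasible flow is supported on a spanning tree. This tree has $2n-2$ edges, and each row has degree at least two, hence exactly two. We regard it as a tree $T$ on the columns with edges labelled by rows.

Conversely, every such $T$ carries a positive feasible flow. To see this, root $T$ at each column in turn, match each row to its end farther from the root, and add the $n$ matchings.

Given $T$, define $u_i$ and $w_j$ by $w_1=0$ and $\xi_{ij}=u_i-w_j$ for both ends $j$ of edge $i$. This change of variables has determinant $\pm1$. By duality, $T$ is optimal exactly when $\xi_{ij}\ge u_i-w_j$ for all $i<n$ and all $j$. Almost surely exactly one tree is optimal. Integrating out the other costs shows that $(T,u,w)$ has density
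$$n^{-(2n-2)}\prod_{i<n}e^{-\Phi(u_i)} \tag{5.2}$$
on the set where each $u_i$ exceeds $w_j$ at both ends of edge $i$.

Let $u_n=\min_j(\xi_{nj}+w_j)$, attained at $o$. Root $T$ at $o$, let $r(j)$ label the edge from $j$ to its parent, and put $r(o)=n$ and $U_j=u_{r(j)}$. By duality $r$ is the optimal assignment. Lack of memory gives (iii). Given $w$, row $n$ is independent of the rest, so (5.2) gives the first statement in (ii).

Integrating (5.2) over $u$ and summing over $T$ gives a constant times the weighted number $\mathcal T(w)$ of trees on the columns. Here the edge between the columns of ranks $i'<i$ has weight $K_i=n^{-1}\int_{w_{(i)}}^\infty e^{-\Phi}$. For $2\le i\le n$, the vector $(1,\dots,1,-(i-1),0,\dots,0)$ with $i-1$ ones is an eigenvector of the weighted Laplacian. Its eigenvalue is
$$iK_i+\sum_{k>i}K_k=\int_{w_{(i)}}^\infty\Phi'e^{-\Phi}=e^{-\Phi(w_{(i)})}.$$
Since $\Phi(w_{(1)})=0$, the matrix-tree theorem gives
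$$n\mathcal T(w)=\exp\Bigl(-\sum_j\Phi(w_j)\Bigr)=\exp\Bigl(-\sum_i\frac{i(n-i)}n\,(w_{(i+1)}-w_{(i)})\Bigr).$$
This proves (i). The conditioning event in (ii) has probability $\mathcal T(w)\prod_{j\ne o}e^{\Phi(w_j)}=e^{-\Phi(w_o)}/n$. ∎

We call $a(j,k)$ the *price* of the arc $j\to k$, and add prices along paths and cycles. The assignment $r(j)\mapsto\gamma(j)$ costs $\mathrm{AP}+\sum_ja(j,\gamma(j))$. Moving up the tree is free.

Call $w$ *regular* if
$$w_{(n)}-w_{(1)}\le16\log n,\qquad \bigl|e^{-\Phi(w_{(i)})}-(1-i/n)\bigr|\le n^{-1/3}\ \text{ for all } i. \tag{5.3}$$
This has probability $1-O(n^{-3})$. Indeed, (i) gives $\mathbb Ee^{(w_{(n)}-w_{(1)})/4}\le en$. It also shows that the increments of $\Phi(w_{(i)})$ are independent exponentials with rates $n-i$. Hence the numbers $e^{-\Phi(w_{(i)})}$, $i\ge2$, are the order statistics of $n-1$ independent uniform variables, and Hoeffding's inequality applies.

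The *free model* is obtained by dropping the conditioning in (ii) and keeping (iii). For regular $w$, the conditioning event has probability at least $n^{-17}$. Thus **an event of free probability $n^{-\omega(1)}$, uniformly over regular $w$, has true probability $O(n^{-3})$.** In the free model with regular $w$, (5.1) gives
$$\mathbb P(U_j>u)=e^{\Phi(w_j)-\Phi(u)}\quad(u\ge w_j),\qquad \mathbb P(p(j)=k)\le\Lambda/n. \tag{5.4}$$
For the second bound we use that $\Phi'=1$ above $w_{(n)}$.

### 5.2. Costs and prices

Let $Y_j=U_j-w_j$ be the cost of the matched entry in column $j$. Throughout, $v_1,\dots,v_k$ are distinct uniformly chosen vertices, independent of the costs.

**Lemma 5.2.**

1. *For fixed $k$, the variables $Y_{v_1},\dots,Y_{v_k}$ converge jointly to independent variables with tail $h$.*
2. *For all $k$ and $n^{-1/4}\le y\le1$, we have $\mathbb P(\min_iY_{v_i}>y)\le e^{-ky/10}+O(n^{-3})$.*
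3. *$\mathbb P(\max_jY_j>\Lambda/2)=O(n^{-3})$.*

*Proof.* Work in the free model with regular $w$. By (5.3), $\Phi'=1-e^{-\Phi}+O(n^{-1/3})$. Put $z=e^{-\Phi(w_j)}$ and $J(y)=1/\mathbb P(Y_j>y)$. By (5.4), $J(0)=1$ and $J'=(1+O(n^{-1/3}))J-z$. So $J(y)=z+(1-z)e^y+o(1)$ for fixed $y$, uniformly in $j$, and
$$\frac1n\sum_{j\ne o}\mathbb P(Y_j>y)\to\int_0^1\frac{dz}{z+(1-z)e^y}=h(y).$$
The $Y_j$ are independent. By Hoeffding's inequality, the proportion exceeding $y$ tends to $h(y)$ in probability in the true model too. This proves (i).

If $w_j$ is in the upper half, then $\Phi'\ge1/2$ above $w_j$, so $\mathbb P(Y_j\le y)\ge y/3$ for $y\le1$. For $y\ge n^{-1/4}$, a Chernoff bound shows that at least $ny/10$ of the $Y_j$ are at most $y$, except with free probability $n^{-\omega(1)}$. This proves (ii).

Finally, $\mathbb P(Y_j>\Lambda/2)\le e^{16\log n-\Lambda/2}$ by (5.4). The same bound holds for $Y_o$, since $\mathbb P(U_o>u\mid w)=e^{-\Phi(u)}$. ∎

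The next identity makes the threshold heuristic of Subsection 3.1 exact.

**Lemma 5.3.** *For $y_1,\dots,y_k\ge0$, let $E(y)$ be the event that every cycle $\gamma$ has price at least $\sum_{i:v_i\in\gamma}y_i$. Then*
$$\mathbb P(E(y))=e^{\sum_iy_i/n}\,\mathbb P(Y_{v_i}>y_i\text{ for all }i).$$

*Proof.* The event says that the optimal assignment stays optimal when $y_i$ is added to its entry in column $v_i$, for every $i$. Fix the $v_i$ and an assignment $r$. This translation maps the matrices for which $r$ is optimal and $E(y)$ holds onto those for which $r$ is optimal and all $Y_{v_i}\ge y_i$. It is onto because lowering the entries of $r$ keeps $r$ optimal. It multiplies the density by $e^{-\sum y_i/n}$. Now sum over $r$. ∎

### 5.3. Hubs

Call all vertices *receivers*, except the $\lceil n/\Lambda^2\rceil$ with largest $w_j$. Call $j$ a *sender* if $U_j>w_k$ for every receiver $k$. Given $\mathcal F$, an arc from a sender to a receiver is either a tree arc or has an exponential price of mean $n$.

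**Lemma 5.4.** *Whp the following hold.*

1. *Every set of $s\ge\Lambda$ vertices that is connected by arcs of price at most $\Lambda$, ignoring directions, contains $\tilde\Omega(s)$ receivers.*
2. *Every upward path with $\Lambda^4$ vertices has senders in both even and odd positions.*
3. *For every $d\ge1$, each vertex has at most $8d^2\Lambda^2$ descendants within distance $d$.*

*Proof.* We work in the free model with regular $w$. All failure probabilities will be $n^{-\omega(1)}$.

(i) Any $i$ given arcs with a common tail all have price at most $\Lambda$ with probability at most $(i+1)(\Lambda/n)^i\le(2\Lambda/n)^i$. Here we allow one of them to be the parent arc. Different tails are independent, so the last bound holds for any $i$ arcs.

It follows that all degrees in the graph of these arcs are at most $\Lambda^2$. Also, the expected number of its subtrees consisting of $\Lambda$ non-receivers is at most
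$$\binom{\lceil n/\Lambda^2\rceil}{\Lambda}\Lambda^{\Lambda-2}(4\Lambda/n)^{\Lambda-1}=n^{-\omega(1)}.$$
So the non-receivers form components with fewer than $\Lambda$ vertices. A connected set of size $s\ge\Lambda$ then contains at least $s/(1+\Lambda^3)$ receivers.

(ii) Follow the parent map from a given vertex. By (5.3) and (5.4), each new vertex other than $o$ is a sender with conditional probability at least $1/(2\Lambda^2)$. Take a union bound over the starting vertex and the parity.

(iii) Fix $z$ and $d$, and let $X$ count the vertices that reach $z$ in at most $d$ parent steps. Follow $d$ steps from each of $\Lambda$ independent uniform vertices in turn. To reach $z$, a trajectory must hit $z$ or an earlier trajectory, either at its start or by a newly exposed step. This has conditional probability at most $2d\cdot2d\Lambda\cdot\Lambda/n$. Hence $\mathbb EX^\Lambda\le(4d^2\Lambda^2)^\Lambda$, and $\mathbb P(X>8d^2\Lambda^2)\le2^{-\Lambda}$. ∎

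Put $L=\lfloor n^{1/200}\rfloor$. A *hub* is a subtree together with some of its receivers, called *entrances*, and some of its senders, called *exits*. We require that every entrance is joined to every exit by an upward path with an even number of vertices. Thus a hub can be crossed at price zero.

**Lemma 5.5.** *If the conclusions of Lemma 5.4 hold, there are $N=\tilde\Omega(n/L^2)$ disjoint hubs, each with $\tilde O(L^2)$ vertices, $\tilde\Omega(n/N)$ entrances and $\tilde\Omega(L)$ exits.*

*Proof.* By (iii), all but $o(n)$ vertices have depth at least $L$. Delete the parent edges of the vertices whose depth lies in one residue class modulo $3L$. Averaging over the class, we may arrange that at least $n/2$ vertices keep $L$ ancestors. We work in the resulting forest, whose components have size $\tilde O(L^2)$ by (iii).

Give a vertex *level* $i$ if its number of descendants, itself included, is in $[2^i,2^{i+1})$. A vertex has at most one child of its own level, so each level splits into maximal upward paths, which we call *chains*. The tops of distinct chains of one level have disjoint sets of descendants.

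Levels do not decrease upwards, and there are at most $\log_2(2n)$ of them. Each of our $n/2$ vertices is therefore a descendant of the top of a chain with at least $L/\log_2(2n)$ vertices. Some level $i$ accounts for $\tilde\Omega(n)$ of them. Take as hubs the descendant sets of the tops of such chains of level $i$. If there are $N$ of these, then $N2^i=\tilde\Omega(n)$. Moreover $2^i=\tilde O(L^2)$, and $2^i\ge\Lambda$ because a chain of level $i$ has at most $2^i$ vertices.

In each hub, the lowest vertex of the chain has at least $2^i$ descendants. By (i), they include $\tilde\Omega(2^i)$ receivers whose depths have the same parity. These are the entrances. The exits are the senders on the chain whose depths have the opposite parity, and by (ii) there are $\tilde\Omega(L)$ of them. ∎

### 5.4. Cheap cycles

Put $t=L^3$. From a vertex $v$, run Dijkstra's algorithm backwards, as follows. Start with $S=\{v\}$ and $d(v)=0$. Repeatedly add a vertex $z\notin S$ minimizing
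$$d(z):=\min_{x\in S}\bigl(a(z,x)+d(x)\bigr),$$
breaking ties by label. Stop when $|S|=t$, or when the next value would exceed $\Lambda$. Let $R(v)$ be the value of $d$ at the last vertex added.

**Lemma 5.6.** *Uniformly for $k\le\Lambda^2$, whp the following hold.*

1. *Every cycle $\gamma$ has price at least $\sum_{i:v_i\in\gamma}R(v_i)$.*
2. *There are cycles $\gamma_i\ni v_i$ of price at most $R(v_i)+n^{-1/500}$, and $\lceil n^{1/10}\rceil$ further cycles of even length and price at most $n^{-1/500}$. All these cycles are disjoint and have length at most $n^{1/50}$.*

*Proof.* Let $S_i$ be the set found from $v_i$, and $R_i=R(v_i)$. Let $P_i$ be the upward path of length $L$ from $v_i$, which exists whp.

*Step 1: the searches do not collide.* Condition on $\mathcal F$, assuming Lemma 5.4(iii), and run the searches in turn. Whenever a vertex joins a search, reveal all arcs into it of price at most $\Lambda$. Call the $v_i$ and the tails of the revealed non-tree arcs *seeds*, counted with multiplicity. Every vertex of $S_i$ is a descendant, within distance $t$, of a seed of the $i$th search.

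Say that a *collision* occurs when two seeds are within tree distance $2t$. Before the first collision no vertex joins two searches. Up to that time, the seeds are thus dominated by the $v_i$ together with $kt$ independent random sets of density $\Lambda/n$. Tree balls of radius $2t$ have $\tilde O(t^2)$ vertices, by Lemma 5.4(iii). A collision therefore has probability $\tilde O(t^4/n)=o(1)$.

If there is no collision, the sets $S_i\cup P_i$ are disjoint and $S_i\cap P_i=\{v_i\}$. Moreover,
$$\text{no arc from }v_i\text{ into }S_i\text{ has price at most }\Lambda. \tag{5.5}$$
Indeed, $p(v_i)\notin S_i$, and a non-tree arc would make $v_i$ a seed twice.

By Lemmas 5.3 and 5.2(iii), whp every $v_i$ lies on a cycle of price at most $\Lambda$. If $|S_i|<t$, this cycle would lie within $S_i$, contrary to (5.5). So whp $|S_i|=t$ for all $i$, and by Lemma 5.4(i) each $S_i$ contains $\tilde\Omega(t)$ receivers.

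*Step 2: proof of (i).* A path to $v_i$ from outside $S_i$ has price at least $R_i$. If $\gamma$ contains several of the $v_i$, cut it at these vertices and apply this to each piece. If it contains only $v_i$, then either its next vertex is outside $S_i$, or its next arc has price above $\Lambda\ge R_i$ by (5.5).

*Step 3: proof of (ii).* We now condition only on $\mathcal F$, the $v_i$, the sets $S_i$, and the prices inside each $S_i$. We may assume the properties above that these data determine: disjointness, the sizes and receiver counts of the $S_i$, Lemma 5.4(ii), and the existence of the hubs.

The only information on the other prices is that $a(z,x)\ge R_i-d(x)$ for $x\in S_i$ and $z\notin S_i$. They are therefore still independent. If in addition $z$ is a sender, $x$ is a receiver and $x\ne p(z)$, then $a(z,x)+d(x)-R_i$ is exponential with mean $n$.

Discard the $\tilde O(t)$ hubs meeting some $S_i\cup P_i$, and keep the name $N$ for the number left. Put $\varepsilon=L^{-1/2}$. Draw an arc from one hub to another if some arc from an exit of the first to an entrance of the second has price at most $\varepsilon$. These arcs appear independently, each with probability $\tilde\Omega(L^{1/2}/N)$. By a union bound over at most $4^N$ pairs of sets, whp there is an arc from any set of at least $N/20$ hubs to any disjoint such set. Hence Lemma 4.2 applies to the hub digraph with $\alpha=1/10$.

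For $i=1,\dots,k$, let $W$ be the set of hubs used so far. We look for two arcs:

- an arc of price at most $\varepsilon$ from a sender on $P_i$ to an entrance of a hub in $G(W)$;
- an arc $z\to x$ from an exit of a hub in $G(W)$ to a receiver in $S_i$, with $a(z,x)+d(x)\le R_i+\varepsilon$.

There are $\tilde\Omega(Ln)$ candidates of the first kind and $\tilde\Omega(NLt)=\tilde\Omega(L^2n)$ of the second. None has been examined earlier in this step, and each succeeds independently with probability at least $1-e^{-\varepsilon/n}$. So both arcs exist with probability $1-n^{-\omega(1)}$.

Go from $v_i$ up $P_i$, take the first arc, pass through $O(\log^3n)$ unused hubs, take the second arc, and return to $v_i$ within $S_i$. This is the cycle $\gamma_i$. Its price is at most $R_i+\tilde O(\varepsilon)$, and its length is $O(t)$.

Finally, apply Lemma 4.2 repeatedly to find $\lceil n^{1/10}\rceil$ disjoint cycles of $O(\log^3n)$ unused hubs each. Throughout, $|W|\le N/\log N$. Every crossing of a hub uses an even number of vertices, so these give even cycles of price $\tilde O(\varepsilon)$ and length $\tilde O(L^2)$. The stated bounds follow from $\varepsilon\sim n^{-1/400}$ and $t\le n^{3/200}$. ∎

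### 5.5. Proof of Theorem 3.1

Condition on $\rho_0$, assuming that it has between $2$ and $2\log n$ cycles. In each cycle $C$, reveal the vertices in $\min(|C|,\Lambda)$ prescribed slots. Together they form a uniform sample $v_1,\dots,v_k$, with $k\le\Lambda^2$, independent of the costs. Let $R_C$ be the least value of $R$ on the sample from $C$. Let $\mathcal G$ be the event in Lemma 5.6.

If $\gamma\rho$ is a tour, then $\gamma$ moves a vertex of every cycle of $\rho$, and Lemma 5.6(i) bounds its price from below. For an upper bound, condition on the costs and the sample. Apply Lemma 4.1, taking for $\gamma_C$ the cycle through the vertex attaining $R_C$. We obtain, whp,
$$\sum_{|C|\le\Lambda}R_C\ \le\ \mathrm{ATSP}-\mathrm{AP}\ \le\ \sum_CR_C+4n^{-1/500}\log n. \tag{5.6}$$
The last assertion of Lemma 4.1 gives in the same way
$$\mathrm{AP}^\circ-\mathrm{AP}=\sum_{|C|=1}R_C+o_p(1). \tag{5.7}$$

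It remains to find the law of these sums. Consider a prescribed subset $I$ of the sample, with its event $E(y)$ from Lemma 5.3. On $\mathcal G$,
$$\{R(v_i)\ge y_i,\ i\in I\}\ \subseteq\ E(y)\ \subseteq\ \{R(v_i)\ge y_i-n^{-1/500},\ i\in I\}. \tag{5.8}$$
By Lemmas 5.3 and 5.2(i), any fixed number of the $R(v_i)$ converge jointly to independent variables with tail $h$. Together with the Poisson limit of the cycle counts, this shows that the sums $\sum_{|C|=\ell}R_C$, for $\ell\le\ell_0$, converge jointly to the corresponding terms of $Z$.

For longer cycles, (5.8) and Lemmas 5.3 and 5.2(ii) give
$$\mathbb E\bigl[\mathbf 1_{\mathcal G}\min(1,R_C)\mid\rho_0\bigr]\le O(n^{-1/4})+2\int_0^1e^{-y\min(|C|,\Lambda)/10}\,dy=O\Bigl(\frac1{\min(|C|,\Lambda)}\Bigr).$$
The mean number of cycles of length $\ell$ is $1/\ell$. Summing over $|C|>\ell_0$ and averaging over $\rho_0$ therefore gives $O(1/\ell_0+1/\log n)$. Hence $\sum_{|C|>\ell_0}R_C\to0$ in probability as first $n\to\infty$ and then $\ell_0\to\infty$. With (5.6) and (5.7), this proves the theorem for exponential costs.

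Now assume only Condition 2.1, and multiply the costs by $n$. Truncate one cost, and one exponential of mean $n$, at $n^{1/4}$. The squared Hellinger distance between the truncated laws is $O(n^{-9/4})$. The two $n\times n$ matrices can thus be coupled so that whp their truncations agree.

For the exponential matrix, whp $U_j-w_k\le\Lambda$ for all $j,k$, by (5.3) and Lemma 5.2(iii). The same dual solution then shows that $r$ is optimal for both matrices. In either matrix, an assignment using an entry of size at least $n^{1/4}$ costs at least $\mathrm{AP}+n^{1/4}-\Lambda$. The exponential gaps are bounded in probability, so whp all three optimal values agree for the two matrices. ∎

## 6. Sparse digraphs

Let $B$ be the bipartite multigraph defined by the two words of Subsection 2.2. Given its degrees it is a bipartite configuration model. It converges locally in probability to the unimodular Galton–Watson tree with degree generating function (2.1).

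### 6.1. Hall's condition with room to spare

We use the following theorem of Bordenave, Lelarge and Salez [2], which is also the case $b=1$ of [15, Theorem 1]. *Suppose that graphs of bounded average degree converge locally to the unimodular Galton–Watson tree with degree generating function $\psi$. Put $f_\psi(x)=\psi'(1-x)/\psi'(1)$. Then the proportion of vertices missed by a maximum matching tends to the maximum over $[0,1]$ of*
$$F_\psi(x)=x\psi'(1-x)+\psi(1-x)+\psi(1-f_\psi(x))-1 .$$
Differentiation gives
$$F_\psi'(x)=\psi''(1-x)\bigl(f_\psi(f_\psi(x))-x\bigr). \tag{6.1}$$

For $\psi=\varphi$ we drop the subscript and put $g=f\circ f$. Then $f(x)=(e^{\lambda(1-x)}-1)/(e^\lambda-1)$. Further, $F(0)=F(1)=0$, the map $g$ fixes $0$ and $1$, and
$$g'(0)=g'(1)=\nu:=\frac{\varphi''(0)\varphi''(1)}{c^2}=\Bigl(\frac{\lambda/2}{\sinh(\lambda/2)}\Bigr)^2<1. \tag{6.2}$$
The function
$$Q(x):=\frac{x}{1-x}\cdot\frac{f(x)}{1-f(x)}=e^{-\lambda/2}\,\frac{x}{\sinh(\lambda x/2)}\cdot\frac{\sinh(\lambda(1-x)/2)}{1-x}$$
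is strictly decreasing. The ratio of $g(x)/(1-g(x))$ to $x/(1-x)$ is $Q(f(x))/Q(x)$. So $g(x)-x$ has the sign of $x-f(x)$, first negative and then positive. By (6.1), $F<0$ on $(0,1)$.

**Lemma 6.1.** *For every $\alpha>0$ there is $\eta>0$ such that whp every set $S$ on one side of $B$ with $\alpha n\le|S|\le(1-\alpha)n$ has at least $|S|+\eta n$ neighbours.*

*Proof.* *Step 1: there are no small cuts.* We claim that, for some $\beta>0$, whp every set of between $\alpha n$ and $(2-\alpha)n$ vertices sends at least $\beta n$ edges to its complement.

Condition on the degrees. Suppose that a set violating the claim has total degrees $xm$ and $x'm$ on the two sides. Then $|x-x'|\le\beta$, and for small $\beta$ both numbers are bounded away from $0$ and $1$ in terms of $\alpha$ and $c$. Let $H(x)=-x\log x-(1-x)\log(1-x)$. The number of row sets of total degree $xm$ is at most
$$e^{mH(x)/2}\prod_i\bigl(x^{d_i/2}+(1-x)^{d_i/2}\bigr)\le e^{mH(x)/2-\delta n}.$$
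Here $\delta>0$ does not depend on $\beta$, because a positive proportion of the degrees exceed two. The same bound holds for columns.

For a given set, the positions of its letters in the two words must agree apart from at most $\beta n$ places. This has probability at most $\sum_{i\le\beta n}\binom mi/\binom m{x'm}$, which is at most $e^{-m(H(x)+H(x'))/2+\delta n}$ for small $\beta$. A union bound proves the claim.

*Step 2: a perturbation.* Cut each edge of $B$ independently with probability $\varepsilon$, giving each of its ends a new pendant neighbour. Add $\lfloor\varepsilon^2m/(1-\varepsilon)\rfloor$ isolated edges. The resulting graph $B_\varepsilon$ converges locally in probability to the tree with
$$\psi(z)=(1-\theta)\varphi(z)+\theta z,\qquad\text{where }\theta=\varepsilon\psi'(1).$$
We have $F_\psi(0)=0$ and $F_\psi(1)=\theta+\psi(1-\varepsilon)-1=O(\varepsilon^2)$. Also $f_\psi\circ f_\psi=g+O(\varepsilon)$ uniformly.

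By (6.1) and (6.2), in a fixed neighbourhood of $0$ the derivative $F_\psi'$ can be positive only for $x=O(\varepsilon)$, where it is $O(\varepsilon)$. Similarly, near $1$ it can be negative only for $1-x=O(\varepsilon)$, where it is again $O(\varepsilon)$. Away from the endpoints, $F_\psi<0$ for small $\varepsilon$. Thus $\max F_\psi=O(\varepsilon^2)$, and whp $B_\varepsilon$ has a matching missing $O(\varepsilon^2n)$ vertices.

*Step 3.* Put $\eta=\varepsilon\beta/4$. Suppose that a set $S$ in the stated range has neighbourhood $T$ with $|T|<|S|+\eta n$. Choose such a set before cutting. Step 1, applied to $S\cup T$, gives $\beta n$ edges from $T$ to vertices outside $S$. Whp at least $\varepsilon\beta n/2$ of them are cut.

In $B_\varepsilon$, consider $S$ together with the new leaves attached to $T$. Its neighbours are in $T$ or are new leaves attached to $S$. It therefore exceeds its neighbourhood in size by at least $\varepsilon\beta n/4$. For small $\varepsilon$ this contradicts Step 2. ∎

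### 6.2. A perfect matching

Put $s=\lceil n^{1/5}\rceil$, and let $B^-$ consist of the first $m-s$ edges of $B$. Given its degrees, it too is a bipartite configuration model. Whp the last $s$ edges are disjoint, so $B^-$ has no isolated vertex and at most $s$ vertices of degree one on each side. Lemma 6.1 holds for $B^-$, since $s=o(n)$. We need the following variant of the theorem in [9].

**Lemma 6.2.** *Whp $B^-$ has a perfect matching.*

*Proof.* Otherwise, take a smallest set $S$, on either side, violating Hall's condition. Let $k=|S|$, and let $j$ be its total degree. Then $2\le k\le(n+1)/2$. The set has exactly $k-1$ neighbours, each joined to it at least twice, so $j\ge2k-2$. By Lemma 6.1 we may assume $k<\alpha n$, with $\alpha$ as small as we like. Then $j/n$ is small as well.

Fix $\delta>0$ with $(1+\delta)^4\nu<1$, and put
$$A_0=(1+\delta)\varphi''(0)n/2,\qquad A_1=(1+\delta)\varphi''(1)n/2 .$$
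For a small fixed $x>0$, the degrees on each side satisfy, whp,
$$\sum_ix^{d_i}\le A_0x^2,\qquad \sum_i\sum_{l\ge2}\binom{d_i}lx^l\le A_1x^2 .$$
So there are at most $x^{2k-j}A_0^k/k!$ choices of $S$ on a given side. There are at most $x^{2k-2-j}A_1^{k-1}/(k-1)!$ choices of the $j$ half-edges to which it is joined. Each pair of choices occurs with probability $1/\binom{m-s}j$.

For $j=2k$ and small $\alpha$, the product of these bounds is
$$O(k/n)\,\bigl((1+\delta)^4\nu\bigr)^k. \tag{6.3}$$
Increasing $j$ by one multiplies the product by $x^{-2}(j+1)/(m-s-j)\le1/2$.

If $j=2k-i$ with $i\in\{1,2\}$, then $S$ contains at least $i$ vertices of degree one. Choosing $i$ of them first, we have at most $s^iA_0^{k-i}/(k-i)!$ choices of $S$. The resulting product is $O(s^2)$ times (6.3). Summing over $j$ and $k$ gives $O(s^2/n)=o(1)$. ∎

### 6.3. Proof of Theorem 3.2

Choose a perfect matching as a function of $B^-$, and let $A$ be the exchange digraph of $B^-$. A set $X$ has as many external out-neighbours in $A$ as the row set $r(X)$ has neighbours in $B^-$, minus $|X|$. The corresponding statement holds for in-neighbours. Fix $0<\alpha\le1/10$. By Lemma 6.1, whp Lemma 4.2 applies to $A$.

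*Spare cycles.* Call a row or column *deficient* if it has degree less than two in $B^-$. Call one of the last $s$ edges *optional* if neither end is deficient. A positive proportion of the positions in each word carry letters of degree at least three, so whp there are $\Omega(s)$ optional edges.

Condition on $B^-$ and on the positions and ends of the other last edges. The optional edges are then independent and uniform among the pairs of non-deficient ends, because the degree constraint does not involve them.

Reveal them one by one, letting $W$ be the union of the cycles found so far. From any $y\in G(W)$, at least $n/2$ vertices are within distance $\log^3n$ in $A-W$. Every vertex at positive even distance has a predecessor at odd distance, and degrees are at most $\log n$. Hence $\Omega(n/\log n)$ of these vertices are at odd distance.

So, with conditional probability $\Omega(1/\log n)$, the next optional edge gives an arc that closes such an odd path into an even cycle. Whp we obtain $\lceil n^{1/10}\rceil$ disjoint even cycles of length $O(\log^3n)$ in the exchange digraph of $B$, and then we stop.

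*The cycles $\gamma_C$.* Now generate $\rho_0$. For each of its cycles $C$, reveal the vertices in its slots one at a time, making at most $\lceil\log n\rceil$ attempts. Before each attempt, let $W$ consist of all vertices already revealed or lying on a chosen cycle. If the new vertex is in $G(W)$, choose a cycle $\gamma_C$ of length $O(\log^3n)$ through it in $A-W$, and go on to the next $C$.

Each attempt fails with conditional probability at most $4\alpha$. The probability that some $C$ receives no cycle is therefore at most
$$\sum_{\ell\ge1}\frac{(4\alpha)^\ell}{\ell}+o(1)=O(\alpha)+o(1).$$
Whp only $O(\log^2n)$ vertices are revealed, and none lies on a cycle chosen before it was revealed. The other vertices are still uniformly placed, so Lemma 4.1 gives a Hamilton cycle with probability $1-O(\alpha)-o(1)$. Since $\alpha$ is arbitrary, the multigraph is whp Hamiltonian, and hence so is $D^{\ge2}_{n,m}$. ∎
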